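\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\B}{\mathbf{B}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[A Reider-type theorem for Calabi--Yau manifolds]{A Reider-type theorem and syzygies for Calabi--Yau manifolds of any dimension}
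\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,L)$ be a polarized manifold with $-K_X$ nef, for instance an abelian, Calabi--Yau or hyperk\"ahler manifold. We show that the embedding properties of $L$ are controlled by the subvarieties of Kodaira dimension at most zero. If those of dimension at least two have large degree, then $L$ is free unless there is a curve of genus one and degree one, and very ample unless there is such a curve of degree at most two. There is a similar exact criterion for $k$-very ampleness. This extends the theorems of Saint-Donat and Reider on surfaces with trivial canonical class to all dimensions. If rational and elliptic curves have large degree as well, then $L$ satisfies property $(N_p)$ and the Koszul groups $K_{p,1}(X,L;jL)$ vanish. Up to constants, the criterion conjectured by Ito and Lozovanu for abelian varieties thus holds without a group structure.
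\end{abstract}

\maketitle

\section*{Introduction}

On a surface with numerically trivial canonical class, a polarization $L$ of large degree can misbehave for essentially one reason. By Saint-Donat \cite{SD74} and Reider \cite{R88}, it has base points exactly when some curve of genus one has degree one. It fails to be very ample exactly when some curve of genus one has degree at most two. Curves of genus at most one also govern higher order embeddings \cite{BS91,Kn01}. K\"uronya--Lozovanu \cite{KL19} and Agostini--K\"uronya--Lozovanu \cite{AKL19} found a similar picture for syzygies.

In higher dimensions, the numerical criteria of Demailly \cite{D93} and Angehrn--Siu \cite{AS95} ask that \emph{all} subvarieties have large degree. They do not say which subvarieties are responsible for a failure. For abelian varieties an answer was proposed by Ito and Lozovanu \cite{L18}. They conjectured that $L$ satisfies $(N_p)$ as soon as $(L^d\cdot W)>((p+2)d)^d$ for all abelian subvarieties $W$, where $d=\dim W$. Lozovanu's version adds that $K_{p,1}(X,L;jL)=0$ for $j\geq 2$, and he proved it for threefolds with larger constants. Ito \cite{I20} then settled the statement on $(N_p)$ for threefolds, and Jiang \cite{J20} proved it in all dimensions with $2d$ in place of $d$. These proofs depend on the group law.

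Here we show that the same principle holds on every manifold with nef anticanonical class. The role of the abelian subvarieties is played by the subvarieties of Kodaira dimension at most zero.

Throughout, \emph{$X$ is a smooth complex projective variety of dimension $n\geq 2$ with $-K_X$ nef}, and
\[
\nu\ =\ (n+2)^n .
\]
Subvarieties are irreducible and of positive dimension, and $X$ is one of them. The Kodaira dimension $\kappa(W)$ and the plurigenera $P_j(W)$ of a subvariety are those of a resolution. In the statements below, a \emph{curve} is a Cohen--Macaulay closed subscheme $C$ of pure dimension one, and $p_a(C)=1-\chi(\sO_C)$. Recall that $L$ is \emph{$k$-very ample} if $H^0(X,L)\to H^0(Z,L|_Z)$ is surjective for all subschemes $Z$ of length $k+1$.

\begin{theorem}\label{thm:reider}
Let $L$ be an ample line bundle on $X$ and $k\geq 0$ an integer. Suppose that
\[
(L^d\cdot W)\ >\ \big(2n^3(k+2)\big)^{2\nu}
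\]
for every subvariety $W$ of dimension $d\geq 2$ with $\kappa(W)\leq 0$. Then $L$ is $k$-very ample if and only if there is no curve $C\subseteq X$ with
\[
p_a(C)\leq 1\quad\text{and}\quad (L\cdot C)\ \leq\ 2p_a(C)+k-1 .
\]
\end{theorem}

The condition on $C$ does not involve $n$. For $k\leq 1$ it is the one known for K3 surfaces.

\begin{corollary}\label{cor:saintdonat}
Suppose that $L$ satisfies the hypothesis of Theorem~\ref{thm:reider} for $k=1$.
\begin{enumerate}
\item $L$ is globally generated if and only if no curve has $p_a(C)=1$ and $(L\cdot C)=1$.
\item $L$ is very ample if and only if no curve has $p_a(C)=1$ and $(L\cdot C)\leq 2$.
\item $2L$ is globally generated and $3L$ is very ample.
\end{enumerate}
\end{corollary}

For syzygies it is useful to have a slightly larger class of subvarieties. Given an integer $r\geq 1$, call $W$ \emph{$r$-special} if $P_j(W)\leq 1$ for $1\leq j\leq r$. Thus $\kappa(W)\leq 0$ means that $W$ is $r$-special for all $r$. By Ueno \cite[\S 10]{U75}, the $1$-special subvarieties of an abelian variety are the translates of abelian subvarieties.

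\begin{theorem}\label{thm:syzygies}
Let $L$ be an ample line bundle on $X$, and let $p\geq 0$ and $r\geq 1$ be integers. Assume one of the following, where $d=\dim W$:
\begin{enumerate}
\item $(L^d\cdot W)\geq \big(n(n+1)(8nr)^{\nu}(p+2)\big)^d$ for every $r$-special subvariety $W$;
\item $(L^d\cdot W)>\big(8n^5(p+2)\big)^{\nu}$ for every subvariety $W$ with $\kappa(W)\leq 0$.
\end{enumerate}
Then $L$ is very ample and satisfies $(N_p)$, and $K_{p,1}(X,L;jL)=0$ for all $j\geq 1$.
\end{theorem}

By the boundedness of pluricanonical maps \cite{HM06,T06}, there is an $r$ depending only on $n$ such that no $r$-special subvariety is of general type. The recent effective Iitaka theorem, due to OpenAI and reproved in \cite{HLS26}, gives more. We use it only for the next statement.

\begin{corollary}\label{cor:linear}
There is a constant $c_n$, depending only on $n$, such that the conclusions of Theorem~\ref{thm:syzygies} hold whenever $(L^d\cdot W)\geq (c_n(p+2))^d$ for all subvarieties with $\kappa(W)\leq 0$.
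\end{corollary}

Theorem~\ref{thm:syzygies} comes from an estimate for the global Seshadri constant $\epsilon(L)=\inf_x\epsilon(L,x)$. It extends Nakamaye's discovery \cite{N96} that small Seshadri constants on abelian varieties are caused by abelian subvarieties.

\begin{theorem}\label{thm:seshadri}
Let $L$ be an ample $\QQ$-divisor on $X$. Let $\lambda_r(L)$ be the infimum of $(L^d\cdot W)^{1/d}$ over all $r$-special subvarieties $W$, where $d=\dim W$. Then
\[
(8nr)^{-\nu}\,\lambda_r(L)\ \leq\ \epsilon(L)\ \leq\ \lambda_r(L).
\]
\end{theorem}

The closest earlier result concerns very general points of varieties with torsion canonical class. There Hu--Liu--Shen \cite[Lemma 3.2]{HLS26}, building on work of Hu--Ji--Liu, explain a small Seshadri constant by a rational fibration whose fibres are not of general type. Their constant is not explicit. For base points and syzygies one needs all points of $X$, and the subvarieties that occur need not move.

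Our constants are far from optimal. On abelian varieties they are much worse than those of \cite{J20}. We also do not prove an exact criterion for $(N_p)$ in the style of Theorem~\ref{thm:reider}.

\subsection*{Strategy of the proof}
Rescale the polarization to a $\QQ$-divisor $A$ with $\epsilon(A)\geq 1$. As in \cite{N96,EKL95,L18}, we follow the base locus of the divisors in the class of $A$ with multiplicity $t$ at a point, while $t$ grows. In those papers, differentiation shows that multiplicities along the base locus grow linearly in $t$. It is available on abelian varieties, at very general points, or given a bound on the tangent bundle \cite{ELN96}. We derive linear growth from Nadel vanishing, by feeding the sections obtained back into the multiplier ideal. This device is familiar from Siu's work \cite{S98}.

If the dimension of the base locus stays constant over a long interval, a top-dimensional component $W$ has bounded degree, by a B\'ezout argument in the spirit of \cite{D93,ELN96}. It is also a log canonical center of a very small multiple of $A$. Adjunction then leaves no room for two pluricanonical forms of low order on $W$. Adjunction is used in a related way in \cite{HM06,T06,J20}. This proves Theorem~\ref{thm:seshadri}.

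Under the hypothesis of Theorem~\ref{thm:reider}, the same argument shows that the base loci have dimension at most one up to a large value of $t$. The curve embedding argument of Catanese--Franciosi--Hulek--Reid \cite{CFHR99} then produces an obstructing curve, possibly very singular and non-reduced. We bound its genus by reducing to positive characteristic and applying Riemann--Roch to its Frobenius thickenings.

For syzygies we work on blow-ups of diagonals, following Hwang--To \cite{HT11} and Lazarsfeld--Pareschi--Popa \cite{LPP11}. They obtain the necessary positivity from the difference map of an abelian variety. We obtain it from the degree of a bundle of jets. Positivity along the diagonal of a Calabi--Yau variety is also used, for other purposes, in \cite{HLS26,X26}.

\section{Preliminary results}

\subsection{Seshadri constants}
Let $A$ be an ample $\QQ$-divisor, and let $\pi$ be the blow-up of a point $x$, with exceptional divisor $E$. We use the following facts from \cite[\S 5.1]{PAG}. For rational $0<t<\epsilon(A,x)$ the class $\pi^*A-tE$ is ample. Hence $x$ is the only base point of $|mA\otimes\m_x^{mt}|$ for large and divisible $m$. Moreover $\epsilon(A)>0$, and every subvariety $V$ satisfies
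\begin{equation}\label{eq:degree}
(A^{\dim V}\cdot V)\ \geq\ \epsilon(A)^{\dim V}.
\end{equation}

Let $L$ be an ample line bundle. The ample line bundle $n^2L-K_X$ has degree greater than $\binom{n+1}{2}^d$ on every $d$-dimensional subvariety. So $n^2L$ is globally generated by the theorem of Angehrn--Siu \cite[Theorem 10.4.2]{PAG}, and therefore
\begin{equation}\label{eq:AS}
\epsilon(n^2L)\ \geq\ 1 .
\end{equation}

\subsection{Multiplier ideals}
Let $D$ be an effective $\QQ$-divisor and $\fb$ a non-zero ideal sheaf. Besides Nadel vanishing, we need the following results from \cite[Chapter 9]{PAG}.
\begin{itemize}
\item[(M1)] If $\mult_xD<1$, then $\sJ(D)$ is trivial near $x$.
\item[(M2)] Every germ in $\sJ(D)_x$ vanishes at $x$ to order greater than $\mult_xD-n$.
\item[(M3)] (Koll\'ar--Bertini) If $G$ is a general member of a linear system and $0\leq c<1$, then $\sJ(D+cG)=\sJ(D)$ outside the base locus of the system.
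\item[(M4)] (Skoda) $\sJ(\fb^n)\subseteq\fb$.
\item[(M5)] (Subadditivity) $\fb\subseteq\sJ(\fb)\subseteq\sJ(\fb^{1/h})^h$ for every integer $h\geq 1$.
\end{itemize}

\subsection{Adjunction and special subvarieties}
For a $d$-dimensional subvariety $W$ with a resolution $\rho:\widetilde W\to W$, set
\[
k_A(W)\ =\ \big(K_{\widetilde W}\cdot(\rho^*A)^{d-1}\big).
\]
By the projection formula, this is the $A$-degree of the canonical class of the normalization $\overline W$. We call $W$ a \emph{log canonical center} of $(X,\Delta)$ if the pair is log canonical at the generic point of $W$, and $W$ is the center of a divisor of log discrepancy zero.

\begin{lemma}[\textbf{Adjunction}]\label{lem:adjunction}
Let $\Delta\equiv cA$ be an effective $\QQ$-divisor and $W$ a $d$-dimensional log canonical center of $(X,\Delta)$. Then $k_A(W)\leq c\,(A^d\cdot W)$.
\end{lemma}

\begin{proof}
We use Kawamata's subadjunction in the general form of \cite[Theorem 1.2]{FH21}. It writes the pull-back of $K_X+\Delta$ to $\overline W$ as $K_{\overline W}+B+M$, where $B$ is effective and $M$ is the push-forward of a nef divisor on a resolution. Intersect with $A^{d-1}$ and use that $-K_X$ is nef.
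\end{proof}

\begin{lemma}\label{lem:special}
Suppose that $\epsilon(A)\geq 1$.
\begin{enumerate}
\item If $k_A(W)<1/r$, then $W$ is $r$-special.
\item If $A$ is integral and $k_A(W)<1$, then $\kappa(W)\leq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $P_j(W)\geq 2$. Pick a point of $\widetilde W$ where $\rho$ is an isomorphism. Some member of $|jK_{\widetilde W}|$ passes through it, so it has a component that $\rho$ does not contract. This component has $A$-degree at least one by \eqref{eq:degree}, or trivially if $d=1$. Hence $jk_A(W)\geq 1$, which forces $j>r$.

(2) The integer $k_A(W)$ is at most zero, so (1) applies for every $r$.
\end{proof}

\section{Infinitesimal base loci and special subvarieties}

In this section $A$ is an ample $\QQ$-divisor with $\epsilon(A)\geq 1$, and $x\in X$ is an arbitrary point. For rational $t>0$, let $\sD_x(t)$ be the set of effective $\QQ$-divisors $D\sim_{\QQ}A$ with $\mult_xD\geq t$. Put
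\[
\B_x(t)\ =\ \bigcap_{D\in\sD_x(t)}\operatorname{Supp}D ,
\]
with $\B_x(t)=X$ if $\sD_x(t)$ is empty. These closed sets increase with $t$. For sufficiently divisible $m$, the set $\B_x(t)$ is the base locus of the linear system
\[
V_m(t)\ =\ |mA\otimes\m_x^{mt}| .
\]
If $t<\epsilon(A,x)$, then $\B_x(t)=\{x\}$. If $t>\epsilon(A,x)$, then $\dim\B_x(t)\geq 1$, since $\B_x(t)$ contains every integral curve $C$ with $(A\cdot C)<t\mult_xC$. Finally, counting conditions at $x$ gives
\begin{equation}\label{eq:volume}
\vol(\pi^*A-tE)\ \geq\ (A^n)-t^n .
\end{equation}
In particular, $\B_x(t)=X$ implies $(A^n)\leq t^n$.

\subsection{Multiplicities along the base locus}

\begin{proposition}[\textbf{Linear growth}]\label{prop:growth}
Let $0<s<t$ be rational and $y\in\B_x(s)\setminus\{x\}$. Then every $D\in\sD_x(t)$ satisfies
\[
\mult_yD\ \geq\ \frac{t-s}{n(s+1)} .
\]
\end{proposition}

\begin{proof}
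Let $\sigma=\sup\{u\mid y\notin\B_x(u)\}$, so that $0<\sigma\leq s$. Fix rational numbers
\[
\mu>\mult_yD,\qquad \lambda'>n,\qquad \lambda>\lambda'+1/\mu .
\]
Since $\epsilon(\lambda'A,y)>n$, the system $|l\lambda'A\otimes\m_y^{ln}|$ has $y$ as its only base point for large and divisible $l$. Let $G$ be a general member, and set $\Delta=\frac1\mu D+\frac1l G$. By (M1), (M2) and (M3), $y$ is an isolated point of the zero set of $\sJ(\Delta)$.

Fix an integer $m>\lambda$ such that $mA$ is integral. For rational $0<u<\sigma$, choose $M\in\sD_x(u)$ not passing through $y$, and put
\[
\Theta\ =\ \Delta+(m-\lambda)M .
\]
Then $y$ is still an isolated zero of $\sJ(\Theta)$. The class
\[
mA-K_X-\Theta\ \equiv\ (\lambda-\lambda'-1/\mu)A-K_X
\]
is ample, so $H^1(X,\sO_X(mA)\otimes\sJ(\Theta))=0$. Hence there is a section $\varphi$ of $\sO_X(mA)$ with $\varphi(y)\neq 0$ that lies in $\sJ(\Theta)$ on $X\setminus\{y\}$. The definition of $\sigma$ and (M2) give
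\[
m\sigma\ \geq\ \ord_x\varphi\ >\ \frac t\mu+(m-\lambda)u-n .
\]
Letting $u\to\sigma$, we find $t/\mu-n\leq\lambda\sigma\leq\lambda s$. Letting $\lambda'\to n$ and $\lambda\to n+1/\mu$, we get $t-s\leq n(s+1)\mu$. This holds for all rational $\mu>\mult_yD$.
\end{proof}

\subsection{Degrees of the components}

\begin{lemma}[\textbf{B\'ezout bound}]\label{lem:bezout}
Suppose that $\B_x(t)$ has dimension $d$, where $1\leq d<n$, and let $W$ be a $d$-dimensional component. If $\mult_WD\geq\mu>0$ for all $D\in\sD_x(t)$, then
\[
\mu^{n-d}(A^d\cdot W)\ \leq\ t^n .
\]
\end{lemma}

\begin{proof}
Take $m$ sufficiently divisible. Let $f:X'\to X$ be a resolution of the base ideal of $V_m(t)$ that is an isomorphism outside $\B_x(t)$. Write $f^*(mA)=P_m+F_m$, where $P_m$ is the free part and $F_m$ is the fixed divisor.

General members $D_1,\dots,D_{n-d}$ of $V_m(t)$ intersect properly, because the base locus has dimension $d$. Their intersection cycle contains $W$ with coefficient at least $(m\mu)^{n-d}$. Its components outside $\B_x(t)$ represent $f_*(P_m^{n-d})$. Intersecting with $(mA)^d$ gives
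\[
m^n(A^n)\ \geq\ m^n\mu^{n-d}(A^d\cdot W)+\big(P_m^{n-d}\cdot f^*(mA)^d\big).
\]
The last term is at least $(P_m^n)$, as $P_m$ and $f^*(mA)$ are nef and $F_m$ is effective. Thus
\[
\mu^{n-d}(A^d\cdot W)\ \leq\ (A^n)-(P_m^n)/m^n .
\]
This suffices if $(A^n)\leq t^n$. Otherwise $\pi^*A-tE$ is big by \eqref{eq:volume}. The number $(P_m^n)$ is the moving self-intersection of $m(\pi^*A-tE)$, so
\[
\limsup_m\,(P_m^n)/m^n\ =\ \vol(\pi^*A-tE)
\]
by \cite[Theorem 11.4.11]{PAG}. Now apply \eqref{eq:volume} again.
\end{proof}

\subsection{Gaps}

\begin{proposition}\label{prop:gap}
Let $s\geq 1$ be rational, $r\geq 1$ an integer, and $T=r(4ns)^{n+1}$. Suppose that $\B_x(s)$ and $\B_x(T)$ have the same dimension $d$, where $1\leq d<n$. Then every $d$-dimensional component $W$ of $\B_x(s)$ satisfies
\[
(A^d\cdot W)\ \leq\ \frac{(4ns)^n}{2n}\qquad\text{and}\qquad k_A(W)\ \leq\ \frac1{2r}.
\]
\end{proposition}

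\begin{proof}
For $2s\leq t\leq T$, the variety $W$ is a top-dimensional component of $\B_x(t)$. Proposition~\ref{prop:growth}, applied at a general point of $W$, gives
\begin{equation}\label{eq:mult}
\mult_WD\ \geq\ \frac{t}{4ns}\qquad\text{for all } D\in\sD_x(t).
\end{equation}
Taking $t=2s$ in Lemma~\ref{lem:bezout}, we get $(A^d\cdot W)\leq(2n)^{n-1}(2s)^n$. This is the first inequality.

Next take $t=T$. Let $mD$ be a general member of $V_m(T)$, with $m$ sufficiently divisible. Let $c$ be the log canonical threshold of $D$ at the generic point of $W$. By \eqref{eq:mult} and (M2), $c\leq 4n^2s/T<1$. By (M3), the pair $(X,cD)$ is klt outside $\B_x(T)$. A divisor computing $c$ therefore has a center that contains $W$ and lies in $\B_x(T)$. This center must be $W$. So $W$ is a log canonical center of $(X,cD)$, and Lemma~\ref{lem:adjunction} yields
\[
k_A(W)\ \leq\ \frac{4n^2s}{T}\cdot\frac{(4ns)^n}{2n}\ =\ \frac1{2r}.\qedhere
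\]
\end{proof}

All the main results rest on the following consequence.

\begin{theorem}[\textbf{Special subvarieties from base loci}]\label{thm:key}
Let $s\geq 1$ be rational and $r\geq 1$ an integer. If $\dim\B_x(s)\geq e\geq 1$, then there is a subvariety $W$ of dimension $d\geq e$ with
\[
(A^d\cdot W)\ \leq\ (4nrs)^{\nu}\qquad\text{and}\qquad k_A(W)\ <\ 1/r .
\]
\end{theorem}

\begin{proof}
Define $s_1=s$ and $s_{i+1}=r(4ns_i)^{n+1}$. The numbers $u_i=4nrs_i$ satisfy $u_{i+1}\leq u_i^{n+2}$. Hence
\[
(4ns_i)^n\ \leq\ u_1^{\,n(n+2)^{n-1}}\ \leq\ (4nrs)^{\nu}\qquad\text{for } 1\leq i\leq n .
\]
If $\B_x(s_n)=X$, take $W=X$. Indeed, then $(A^n)\leq s_n^n$, and $k_A(X)\leq 0$. Otherwise the $n$ numbers $\dim\B_x(s_i)$ form a non-decreasing sequence in $\{e,\dots,n-1\}$. Two consecutive ones are equal, and Proposition~\ref{prop:gap} provides $W$.
\end{proof}

\section{One-dimensional base loci}

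In this section $L$ is an ample line bundle on $X$.

\subsection{Finding an obstructing curve}
The next lemma is a form of the curve embedding theorem of \cite{CFHR99}. We include the short proof.

\begin{lemma}\label{lem:curve}
Let $S\subseteq X$ be a closed subscheme of dimension at most one and $Z\subseteq X$ a subscheme of length $k+1$. If $H^1(S,\sI_Z\sO_S\otimes L)\neq 0$, then there is a curve $C\subseteq S$ with
\[
(L\cdot C)+2\chi(\sO_C)\ \leq\ k+1 .
\]
\end{lemma}

\begin{proof}
Let $C\subseteq S$ be a minimal closed subscheme with $H^1(C,\sI_Z\sO_C\otimes L)\neq 0$. Dividing $\sO_C$ by an ideal of finite length does not change this group. So $C$ has no zero-dimensional associated points, and it is a curve.

By duality there is a non-zero map $\varphi:\sI_Z\sO_C\otimes L\to\omega_C$. Its kernel is $\mathscr K\otimes L$ for an ideal $\mathscr K\subseteq\sI_Z\sO_C$, which defines a subscheme $C'\subseteq C$. The image of $\varphi$ is $\sI_Z\sO_{C'}\otimes L$. It has non-zero $H^1$, again by duality. Thus $C'=C$, and $\varphi$ is injective.

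The sheaves $\omega_C$ and $\sO_C$ have the same length at each generic point of $C$, so the cokernel of $\varphi$ has finite length. Therefore
\[
\chi(\sO_C)+(L\cdot C)-(k+1)\ \leq\ \chi(\sI_Z\sO_C\otimes L)\ \leq\ \chi(\omega_C)\ =\ -\chi(\sO_C).\qedhere
\]
\end{proof}

\subsection{Bounding the genus}
On a surface, the genus of the obstructing curve is bounded by the Hodge index theorem and adjunction. The following proposition replaces both.

\begin{proposition}[\textbf{Genus bound}]\label{prop:genus}
Let $C\subseteq X$ be a curve and $h,\ell$ positive integers. Suppose that there is an ideal $\fb\subseteq\sI_C^h$, with one-dimensional zero set, such that $\fb\otimes L^{\ell}$ is globally generated. Then
\[
\chi(\sO_C)\ \geq\ -\,n(n-1)\,\frac{\ell}{h}\,(L\cdot C).
\]
\end{proposition}

\begin{proof}
General sections $f_1,\dots,f_{n-1}$ of $\fb\otimes L^{\ell}$ have a one-dimensional common zero set, and they are sections of $\sI_C^h\otimes L^\ell$. Spread out $X$, $L$, $C$ and the $f_i$ over a finitely generated ring, and specialize to a general geometric closed point. This preserves the two properties of the $f_i$, the smoothness of $X$ and the ampleness of $L$. It also preserves the numbers $\chi(\sO_C)$, $(L\cdot C)$ and $(K_X\cdot C)\leq 0$. So we may work over an algebraically closed field of positive characteristic.

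Let $q$ be a power of the characteristic, and let $C_q$ be the subscheme defined by the Frobenius power $\sI_C^{[q]}$. Frobenius is flat on $X$, and $\sO_{C_q}$ is the pull-back of $\sO_C$ under its appropriate iterate. By the splitting principle, $\ch_i(\sO_{C_q})=q^i\ch_i(\sO_C)$. Put $\gamma=\deg\ch_n(\sO_C)$. Riemann--Roch gives
\begin{equation}\label{eq:RR}
\chi(\sO_{C_q}\otimes L^j)\ =\ q^n\gamma+q^{n-1}\Big(j(L\cdot C)-\tfrac12(K_X\cdot C)\Big).
\end{equation}
The case $q=1$, $j=0$ shows that $\chi(\sO_C)\geq\gamma$.

Near each closed point, $\sI_C$ has a reduction $J$ with at most $n$ generators, and $J^{nq}\subseteq J^{[q]}$. By quasi-compactness there is thus a constant $c$, independent of $q$, with
\[
\sI_C^{\,nq+c}\ \subseteq\ \sI_C^{[q]} .
\]
Set $a=\lceil(nq+c)/h\rceil$. Then $C_q$ is a subscheme of the complete intersection curve $S_q$ defined by $f_1^a,\dots,f_{n-1}^a$.

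Choose $j_0$ such that $L^j$ has no higher cohomology on $X$ for all $j\geq j_0$, and take $j=(n-1)a\ell+j_0$. The Koszul resolution of $\sO_{S_q}$ shows that $H^1(S_q,L^j)=0$. As $S_q$ has dimension one, also $H^1(C_q,L^j)=0$. So \eqref{eq:RR} is non-negative for this $j$. Dividing by $q^n$ and letting $q\to\infty$, we obtain
\[
\gamma+n(n-1)\frac{\ell}{h}(L\cdot C)\ \geq\ 0 .\qedhere
\]
\end{proof}

\section{Syzygies vs.\ Seshadri constants}

Let $Y\to X\times X$ be the blow-up of the diagonal. In this section $E$ denotes its exceptional divisor, and a subscript on a divisor of $X$ denotes the pull-back from the corresponding factor.

\begin{proposition}[\textbf{Positivity along the diagonal}]\label{prop:diagonal}
If $A$ is an ample $\QQ$-divisor with $\epsilon(A)\geq 1$, then $(n+1)(A_1+A_2)-E$ is nef on $Y$.
\end{proposition}

\begin{proof}
Let $\Gamma\to Y$ be a morphism from a smooth projective curve. Put $e=(E\cdot\Gamma)$ and $a=((A_1+A_2)\cdot\Gamma)$. We must show that $e\leq(n+1)a$.

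The variety $Y$ parametrizes subschemes of length two together with an ordering of their support. So we get a family $\mathcal Z\subseteq\Gamma\times X$, with projection $f:\mathcal Z\to\Gamma$ flat of degree two, and an exact sequence
\[
0\to\sO_\Gamma(-E)\to f_*\sO_{\mathcal Z}\to\sO_\Gamma\to 0 .
\]
Hence $\chi(\sO_{\mathcal Z})=2\chi(\sO_\Gamma)-e$. By Riemann--Roch, $\deg f_*\mathcal V=\deg\mathcal V-e\rk\mathcal V$ for every vector bundle $\mathcal V$ on $\mathcal Z$. The fibres of $f$ are curvilinear, so $\mathcal Z$ is a local complete intersection. Its conormal bundle $\mathcal N$ has rank $n$, and adjunction gives
\[
\deg\mathcal N\ =\ (K_{\Gamma\times X}\cdot\mathcal Z)+2\chi(\sO_{\mathcal Z})\ =\ (K_X\cdot\mathcal Z)-2e\ \leq\ -2e .
\]

Fix a rational number $\theta>2$. For large and divisible $j$, let $\mathcal E_j$ be the push-forward to $\Gamma$ of $\sO_{\Gamma\times X}/\sI_{\mathcal Z}^j\otimes\sO(j\theta A)$. It is a vector bundle, filtered with quotients $f_*(\Sym^i\mathcal N\otimes\sO(j\theta A))$ for $0\leq i<j$. Thus
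\begin{equation}\label{eq:jets}
\begin{aligned}
\deg\mathcal E_j\ &=\ \sum_{i<j}\binom{i+n-1}{n-1}\Big(j\theta a+\frac in\deg\mathcal N-e\Big)\\
&=\ \binom{j+n-1}{n}\Big(j\theta a+\frac{j-1}{n+1}\deg\mathcal N-e\Big).
\end{aligned}
\end{equation}

Fix one fibre $Z$ of $f$, with associated cycle $x+y$. If $x=y$, then $\theta A-2E_x$ is ample on the blow-up of $x$. If $x\neq y$, then $\theta A-E_x-E_y$ is ample on the blow-up of both points, because this blow-up embeds in the product of the two one-point blow-ups. In either case Serre vanishing gives $H^1(X,\sO_X(j\theta A)\otimes\m_x^j\m_y^j)=0$ for large and divisible $j$.

Since $\m_x\m_y\subseteq\sI_Z$, the space $H^0(X,\sO_X(j\theta A))$ generates $\mathcal E_j$ at the chosen point of $\Gamma$. So $\deg\mathcal E_j\geq 0$. Letting $j\to\infty$ in \eqref{eq:jets} gives $\theta a\geq 2e/(n+1)$. Now let $\theta\to 2$.
\end{proof}

\begin{proposition}\label{prop:Np}
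Let $L$ be an ample line bundle and $p\geq 0$. If $\epsilon(L)>n(n+1)(p+1)$, then the conclusions of Theorem~\ref{thm:syzygies} hold.
\end{proposition}

\begin{proof}
We have $\epsilon(L-K_X)\geq\epsilon(L)>2n$, so $L$ is very ample by \cite[Theorem 5.1.17]{PAG}. Let $L'$ and $L''$ be positive multiples of $L$. Let $M_{L'}$ be the kernel of $H^0(X,L')\otimes\sO_X\to L'$. We claim that
\begin{equation}\label{eq:vanishing}
H^1\big(X,M_{L'}^{\otimes b}\otimes L''\big)=0\qquad\text{for } 1\leq b\leq p+1 .
\end{equation}

The first projection $g:Y\to X$ is smooth. By Kodaira vanishing, $L'$ has no higher cohomology, so $Rg_*\sO_Y(L'_2-E)=M_{L'}$. Let $Y_b$ be the $b$-fold fibre product of $g$. It is smooth, and it maps birationally onto $X^{b+1}$, whose factors we number from $0$ to $b$, the base being the $0$-th. Let $E_1,\dots,E_b$ be the pull-backs of $E$. By the K\"unneth formula, the group in \eqref{eq:vanishing} is $H^1(Y_b,\mathcal L)$, where
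\[
\mathcal L\ =\ L''_0+\sum_{i=1}^b(L'_i-E_i).
\]

Choose a rational number $\alpha$ with $n(n+1)(p+1)<\alpha\leq\epsilon(L)$, and set $A=L/\alpha$. Since $K_{Y_b}=\sum_{i=0}^b(K_X)_i+(n-1)\sum_{i=1}^b E_i$, we have
\begin{align*}
\mathcal L-K_{Y_b}\ =\ & n\sum_{i=1}^b\big((n+1)(A_0+A_i)-E_i\big)\\
&+\big(L''-K_X-bn(n+1)A\big)_0+\sum_{i=1}^b\big(L'-K_X-n(n+1)A\big)_i .
\end{align*}
The first line is nef by Proposition~\ref{prop:diagonal}. The second is the pull-back of an ample class on $X^{b+1}$. Kawamata--Viehweg vanishing now gives \eqref{eq:vanishing}.

For any line bundle $B$, the Koszul group $K_{i,q}(X,B;L')$ embeds in
\[
H^1\big(X,\textstyle\bigwedge^{i+1}M_{L'}\otimes B\otimes L'^{\,q-1}\big),
\]
and $\bigwedge^{i+1}M_{L'}$ is a direct summand of $M_{L'}^{\otimes(i+1)}$. Taking $B=\sO_X$, $L'=L$, $i\leq p$ and $q\geq 2$ gives $(N_p)$. Taking $B=L$, $L'=jL$, $i=p$ and $q=1$ gives $K_{p,1}(X,L;jL)=0$.
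\end{proof}

\section{Proofs of the main results}

\subsection{Seshadri constants}

\begin{proof}[Proof of Theorem~\ref{thm:seshadri}]
The upper bound is \eqref{eq:degree}. For the lower bound, choose a rational number $a$ with $1\leq a\,\epsilon(L)<2$, and put $A=aL$. Some point $x$ has $\epsilon(A,x)<2$, so $\dim\B_x(2)\geq 1$. Theorem~\ref{thm:key} and Lemma~\ref{lem:special}(1) give an $r$-special subvariety $W$ with $(A^d\cdot W)\leq(8nr)^{\nu}$. Hence
\[
\lambda_r(L)\ \leq\ (8nr)^{\nu}/a\ \leq\ (8nr)^{\nu}\,\epsilon(L).\qedhere
\]
\end{proof}

\subsection{Higher syzygies}

\begin{proof}[Proof of Theorem~\ref{thm:syzygies}]
By Proposition~\ref{prop:Np}, it is enough to show that $\epsilon(L)>n(n+1)(p+1)$. Under assumption (1), this follows from Theorem~\ref{thm:seshadri}.

Assume (2), and suppose that the inequality fails. Put $A=n^2L$ and $s=2n^4(p+2)$. By \eqref{eq:AS} we have $1\leq\epsilon(A)<s$, so $\dim\B_x(s)\geq 1$ for some $x$. Apply Theorem~\ref{thm:key} with $r=1$, and then Lemma~\ref{lem:special}(2). We get a subvariety with $\kappa(W)\leq 0$ and $(L^d\cdot W)\leq(4ns)^{\nu}$, contrary to (2).
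\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
The effective Iitaka theorem \cite[Theorem 1.1(ii)]{HLS26} provides integers $m_d$ such that $|m_dK_V|$ defines the Iitaka fibration of every smooth projective $d$-fold $V$ with $K_V$ pseudo-effective. In particular, $\kappa(V)\geq 1$ implies $P_{m_d}(V)\geq 2$. So for $r=\max_{d\leq n}m_d$, every $r$-special subvariety has $\kappa\leq 0$. Now apply Theorem~\ref{thm:syzygies}(1).
\end{proof}

\subsection{The Reider-type theorem}

\begin{proof}[Proof of Theorem~\ref{thm:reider}]
The conditions on $C$ can be rewritten as
\begin{equation}\label{eq:obstruction}
\chi(\sO_C)\geq 0\qquad\text{and}\qquad(L\cdot C)+2\chi(\sO_C)\leq k+1 .
\end{equation}
Put $A=n^2L$ and $s=n^5(k+2)^2$. We have $\epsilon(A)\geq 1$ by \eqref{eq:AS}.

\smallskip
\textbf{Step 1:} \emph{$\dim\B_x(s)\leq 1$ for every $x\in X$.}

Otherwise, Theorem~\ref{thm:key} with $e=2$ and $r=1$ gives a subvariety $W$ of dimension $d\geq 2$ with $k_A(W)<1$ and
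\[
(L^d\cdot W)\ \leq\ (4ns)^{\nu}\ =\ \big(2n^3(k+2)\big)^{2\nu}.
\]
By Lemma~\ref{lem:special}(2) we have $\kappa(W)\leq 0$. This contradicts the hypothesis.

\smallskip
\textbf{Step 2:} \emph{If $L$ is not $k$-very ample, then some curve satisfies \eqref{eq:obstruction}.}

There is a subscheme $Z$ of length $k+1$ with $H^1(X,\sI_Z\otimes L)\neq 0$. Let $x_0+\dots+x_k$ be its cycle, so that $\m_{x_0}\cdots\m_{x_k}\subseteq\sI_Z$. For sufficiently divisible $m$, let $\fb_i$ be the base ideal of $|mA\otimes\m_{x_i}^{ms}|$. Set
\[
\fb=\fb_0\cdots\fb_k,\qquad \ell=(k+1)n^2m,\qquad h=ms/n .
\]
Then $\fb\subseteq\sI_Z^{nh}$, and $\fb\otimes L^{\ell}$ is globally generated. By Step 1, the zero set of $\fb$ has dimension at most one. Moreover,
\begin{equation}\label{eq:ratio}
\frac{\ell}{h}\ =\ \frac{k+1}{n^2(k+2)^2}\ <\ \frac{1}{n^2(k+3)} .
\end{equation}

Let $S$ be the subscheme defined by $\sJ=\sJ(\fb^{1/h})$. By (M4) and (M5),
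\[
\sJ\subseteq\sI_Z\qquad\text{and}\qquad\fb\subseteq\sJ^h .
\]
In particular, $\dim S\leq 1$. The class $L-K_X-\frac{\ell}{h}L$ is ample, so Nadel vanishing gives $H^1(X,\sJ\otimes L)=0$. Hence $H^1(X,\sI_Z\otimes L)$ injects into $H^1(S,\sI_Z\sO_S\otimes L)$. Lemma~\ref{lem:curve} produces a curve $C\subseteq S$ that satisfies the second inequality in \eqref{eq:obstruction}.

Suppose that $b=-\chi(\sO_C)$ is positive. Then $(L\cdot C)\leq k+1+2b\leq(k+3)b$. On the other hand $\fb\subseteq\sI_C^h$, so Proposition~\ref{prop:genus} and \eqref{eq:ratio} give $b<(L\cdot C)/(k+3)$. This is a contradiction, and $C$ satisfies \eqref{eq:obstruction}.

\smallskip
\textbf{Step 3:} \emph{If a curve $C$ satisfies \eqref{eq:obstruction}, then $L$ is not $k$-very ample.}

Suppose that $L$ is $k$-very ample. Then it is globally generated, and a general section cuts out a Cartier divisor $Z$ on $C$ of length $(L\cdot C)\leq k+1$. The map $H^0(C,L^j)\to H^0(Z,L^j)$ is surjective for $j=1$. Multiplying by a section that does not vanish on $Z$, we see that it is surjective for all $j\geq 1$. So there are injections
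\[
H^1(C,\sO_C)\hookrightarrow H^1(C,L)\hookrightarrow H^1(C,L^2)\hookrightarrow\cdots,
\]
and all these groups are zero by Serre vanishing. It follows that $\chi(\sO_C)\geq 1$, and then
\[
h^0(C,L)\ =\ (L\cdot C)+\chi(\sO_C)\ \leq\ k .
\]
Thus $L$ cannot separate $k+1$ points of $C$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:saintdonat}]
The hypothesis for $k=1$ implies the one for $k=0$, and it passes to multiples of $L$. For $k\leq 1$, the inequalities $1\leq(L\cdot C)\leq 2p_a(C)+k-1$ and $p_a(C)\leq 1$ force $p_a(C)=1$. This gives (1) and (2). Applying them to $2L$ and $3L$ gives (3).
\end{proof}

\begin{example}
In Theorem~\ref{thm:reider}, some hypothesis is needed in each dimension $2\leq d\leq n$. Let $(W,\Theta)$ be a simple principally polarized abelian variety of dimension $d$. Let $(W',L')$ be a polarized abelian variety of dimension $n-d$. On $X=W\times W'$, take $L=\Theta\boxtimes L'^{\,m}$ with $m$ large. A subvariety of degree less than $m$ lies in a translate of $W$. Among these subvarieties, only the translates of $W$ have $\kappa\leq 0$. In particular there is no curve of genus one and degree one. Nevertheless, $L$ has a base divisor.
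\end{example}

\end{document}
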